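\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\qed}{\hfill$\blacksquare$}

\begin{document}

\title{TWO-TERM SELF-ENERGY AND BINDING OF ELECTRONS IN NON-PERTURBATIVE QED}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study non-relativistic charges minimally coupled to a quantized radiation
field with a sharp ultraviolet cutoff $\Lambda$. The ground state energy of one
particle is shown to be
$c_0\alpha^{2/7}\Lambda^{12/7}+c_1\alpha^{3/7}\Lambda^{11/7}+o(\Lambda^{11/7})$,
with explicit $c_0,c_1>0$. The first term was recently established by Futakuchi;
the second is new. Both terms are also found for $N$ bosons. For $N$ fermions we
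determine the leading term, which is of order $N\alpha^{2/7}\Lambda^{12/7}$,
uniformly in $N$. It follows that fermions bind when the cutoff is large, which
answers a question of Lieb and Loss.
\end{abstract}

\section{Introduction}

A charged particle disturbs the zero-point motion of the radiation field around
it, and this costs energy. The cost is finite when photon momenta are cut off at
$\Lambda$, and it diverges as $\Lambda\to\infty$ at fixed bare mass and charge.
It has to be subtracted before any finite quantity can be discussed, so one
wants to know it accurately. One also wants to know whether it is additive, since
otherwise no subtraction made one particle at a time can remove it.

Lieb and Loss \cite{LL} found that perturbation theory, which predicts
$\alpha\Lambda^2$, fails for this problem. They placed the self-energy between
multiples of $\alpha^{1/2}\Lambda^{3/2}$ and $\alpha^{2/7}\Lambda^{12/7}$, and
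gave the same bounds, multiplied by $N$, for $N$ fermions. They showed that bosons
bind and left the corresponding question for fermions open. Bach and Hach
\cite{BH} reduced the leading asymptotics of the best {\it product} state to the
functional (\ref{func}) below. Recently Futakuchi \cite{F} proved that this
functional gives the leading term of the true one-particle energy, constant
included. As far as we know, no further term has been identified, and the fermion
bounds of \cite{LL} have not been improved.

Here we find the second term for one particle and for bosons, and the leading
term for fermions. We now fix the notation and state the theorems.

Units are those of \cite{LL}, with the volume taken infinite:
\begin{equation}
A(x)=\sum_{\sigma=1,2}\int_{|k|<\Lambda}
\frac{\varepsilon_\sigma(k)}{\sqrt{2(2\pi)^3|k|}}
\bigl[a_\sigma(k)e^{ik\cdot x}+a^*_\sigma(k)e^{-ik\cdot x}\bigr]\,dk ,
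\end{equation}
and $H_f=\sum_\sigma\int|k|a_\sigma^*(k)a_\sigma(k)\,dk$. For the polarization
vectors we take the two angular unit vectors of spherical coordinates. The
Hamiltonian is
\begin{equation}
H(N)=\sum_{j=1}^N\frac12\bigl(p_j+\sqrt\alpha A(x_j)\bigr)^2+H_f ,
\qquad p=-i\nabla .
\label{ham}
\end{equation}
The bottom of its spectrum is called $E_0$ for $N=1$, $E_0^{boson}(N)$ on
symmetric functions, and $E_0^{fermion}(N)$ on $\wedge^NL^2(\R^3;\C^q)$, each
tensored with Fock space. Electrons have $q=2$. Throughout, $\alpha>0$ and $q$ are
arbitrary but fixed, and constants $C$ may depend on them but not on $N$ or
$\Lambda$.

Let
\begin{equation}
\mathcal E(\phi)=\frac12\int|\nabla\phi|^2+\beta\int|\phi| ,\qquad
\beta=\frac1{6\pi^2}.
\label{func}
\end{equation}
By scaling, minimizing $\mathcal E$ at fixed $\|\phi\|_2$ amounts to finding the
sharp constant and the optimizers in Nash's inequality. This was done by Carlen
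and Loss \cite{CL}, whose theorem reads as follows in our normalization. Let
$z_0=4.4934\ldots$ be the first positive root of $\tan z=z$, and let
$\kappa^7=5z_0^3/(54\pi^3)$. Then
\begin{equation}
\mathcal E(\phi)\ge c_0\|\phi\|_2^{10/7},\qquad
c_0=\tfrac7{10}\kappa^2\approx0.482 .
\label{nash}
\end{equation}
Up to translations, the only $\phi\ge0$ with $\|\phi\|_2=1$ that gives equality is
\begin{equation}
\phi_*(x)=\frac{\beta}{\kappa^2}
\Bigl(1-\frac{\sin\kappa|x|}{\kappa|x|\cos z_0}\Bigr)
\quad\text{for }|x|\le z_0/\kappa,\qquad\phi_*(x)=0\quad\text{otherwise}.
\end{equation}
Put $J(u,v)=u\log\frac{2u}{u+v}+v\log\frac{2v}{u+v}$ and
\begin{equation}
c_1=\frac1{8\pi^4}\iint\frac{J(\phi_*(x),\phi_*(y))}{|x-y|^4}\,dx\,dy .
\end{equation}
We have $0<c_1<\infty$, because $0<J(u,v)\le2(\sqrt u-\sqrt v)^2$ for $u\ne v$ and
$\sqrt{\phi_*}$ is Lipschitz.

\begin{theorem}\label{one}
As $\Lambda\to\infty$,
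\begin{equation}
E_0=c_0\,\alpha^{2/7}\Lambda^{12/7}+\bigl(c_1+o(1)\bigr)\,\alpha^{3/7}\Lambda^{11/7}.
\end{equation}
\end{theorem}

The first term is that of \cite{F}, where our $\alpha$ is written $4\pi\alpha$.
The second is a surface term in momentum space, produced by the sharp edge
$|k|=\Lambda$. Our trial state is a product state, so correlations between
particle and field contribute to neither term.

\begin{theorem}\label{bos}
As $N\Lambda\to\infty$,
\begin{equation}
E_0^{boson}(N)=c_0\,N^{5/7}\alpha^{2/7}\Lambda^{12/7}
+\bigl(c_1+o(1)\bigr)\,N^{4/7}\alpha^{3/7}\Lambda^{11/7}.
\end{equation}
\end{theorem}

Fermions bring in something new. A slowly varying classical magnetic field costs
nothing on the scale $\Lambda^{12/7}$, and there is no diamagnetic inequality to
prevent fermions from profiting by it. The limiting problem therefore includes a
minimization over such fields:
\begin{equation}
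e_q(N)=\inf\Bigl\{\frac12\sum_{j=1}^N\|(p+A_0)u_j\|_2^2
+\beta\int\Bigl(\sum_{j=1}^N|u_j|^2\Bigr)^{1/2}\Bigr\}.
\label{eq}
\end{equation}
The infimum is over orthonormal $u_j\in C_c^\infty(\R^3;\C^q)$ and over
$A_0\in C_c^\infty(\R^3;\R^3)$.

\begin{theorem}\label{fer}
The fermion energy satisfies
\begin{equation}
\lim_{\Lambda\to\infty}\ \sup_{N\ge1}\ \frac1N
\Bigl|\frac{E_0^{fermion}(N)}{\alpha^{2/7}\Lambda^{12/7}}-e_q(N)\Bigr|=0 .
\label{ferlim}
\end{equation}
The limit $e_q=\lim_Ne_q(N)/N$ exists and equals $\inf_Ne_q(N)/N$. With a
universal $c>0$,
\begin{equation}
c\,q^{-2/7}\le e_q\le\Bigl(\frac{45\pi}{4z_0^3\,q}\Bigr)^{2/7}c_0<0.77\,q^{-2/7}c_0 .
\label{eqb}
\end{equation}
\end{theorem}

\begin{corollary}\label{bind}
There are $\Lambda_0$ and $N_0$ such that $E_0^{fermion}(N)\le0.9\,NE_0$ whenever
$\Lambda\ge\Lambda_0$ and $N\ge N_0$. If $q\ge2$ one can take $N_0=2$.
\end{corollary}

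Thus the exclusion principle makes the self-energy extensive but not additive.
For many electrons and large cutoff, the binding energy exceeds a third of the
self-energy of the separated particles. Theorem \ref{fer} and its corollary remain
true when the Coulomb repulsion is added. All this is without mass
renormalization. The Pauli and relativistic kinetic energies, also considered in
\cite{LL}, are not treated here.

The main work is the lower bound. We freeze the field and then apply a Hardy-type
inequality in the space of fields. These two steps also occur in \cite{F}, and the
second is a form of the commutator method of \cite{LL,LY}. The difference is that
our Hardy inequality is built from the {\it current} of a thermal state of the
particles in the frozen field. The diamagnetic response of that current yields the
zero-point energy, surface term included, and the paramagnetic response is shown
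to be small for every field. No division of space into small blocks is needed.
This is what makes the error small enough, and uniform in $N$.

\section{ENERGY BOUNDS AT LARGE CUTOFF}

Let $K=(\Lambda/\alpha)^{1/7}$. Measure lengths in units of $K/\Lambda$ and
energies in units of $(\Lambda/K)^2=\alpha^{2/7}\Lambda^{12/7}$, and absorb
$\sqrt\alpha$ into $A$. The cutoff is then $K$. In the Schr\"odinger
representation of the field the energy of a state becomes
\begin{equation}
\frac12\sum_j\|(p_j+A(x_j))\Psi\|^2+\frac12\|(K^{-3}\nabla_A+\nu A)\Psi\|^2,
\qquad \nu=\frac{|k|}{\alpha K^3}\le\frac1{\alpha K^2}.
\label{scaled}
\end{equation}
Write $E(N)$ for the fermion energy in these units. Theorem \ref{one} says that
$E(1)=c_0+c_1/K+o(1/K)$.

Let $P$ be the projection in $L^2(\R^3;\C^3)$ onto divergence-free fields with
momenta $|k|<K$. The diagonal of its kernel has trace $2\beta K^3$. Call an
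operator $\gamma$ on $L^2(\R^3;\C^q)$ {\it admissible} if $0\le\gamma\le1$,
$\Tr\gamma\le N$, $\Tr p^2\gamma<\infty$, and its density $\rho_\gamma$ is bounded
and compactly supported. Put
\[
T(\gamma)=\inf_{A_0\in C_c^\infty}\tfrac12\Tr(p+A_0)^2\gamma,\qquad
F_\mu(t)=\frac t{\sqrt{t+\mu^2}} .
\]

\begin{lemma}\label{lower}
Let $\mu=K^{-4/5}$. For $K\ge C$ and all $N$,
\[
E(N)\ge\inf_{\gamma\ {\rm admissible}}
\Bigl\{T(\gamma)+\frac{\Tr F_\mu(P\rho_\gamma P)}{2K^3}+N-\Tr\gamma\Bigr\}
-CNK^{-11/10}\log K .
\]
\end{lemma}

The proof has four steps. We set $\theta=K^{-11/10}$, so that
$K^{-3}\mu^{-1}\theta^{-1}=\theta$.

\medskip
{\bf Step 1}: We confine the particles, using the symmetric localization of
\cite{LL2}. Take a real $g\in C_c^\infty(\{|x|<K\})$ with $\|g\|_2=1$ and
$\|\nabla g\|_2\le C/K$. For $Y\in\R^{3N}$ let
\[
G_Y(x_1,\dots,x_N)=\Bigl(\frac1{N!}\sum_{\pi\in S_N}\prod_jg(x_j-y_{\pi j})^2\Bigr)^{1/2}.
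\]
This function is symmetric and $\int G_Y^2\,dY=1$. By Schwarz's inequality,
$\int|\nabla G_Y|^2dY\le N\|\nabla g\|_2^2$. At a cost $CNK^{-2}$, the IMS formula
therefore lets us impose Dirichlet conditions on a bounded open set $\Omega$ (a
union of $N$ balls) with $|\Omega|\le CNK^3$.

Next we pass to finitely many modes. A form core is spanned by products of smooth
particle functions, compactly supported in $\Omega^N$, with states of finitely
many photons whose wave functions are continuous and compactly supported off the
$k_3$-axis. The norm and energy of such a vector are limits of Riemann sums over
$(2\pi/L)\mathbb Z^3\setminus\{0\}$. These sums are the norm and energy of a
vector for the field in a periodic box of side $L$. It is thus enough to prove the
bound in such a box, up to an error that vanishes as $L\to\infty$ with $K,N,\Omega$
fixed.

Now $A$ ranges over the finite-dimensional Euclidean space $\mathcal V$ of real,
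divergence-free, periodic fields with momenta $0<|k|<K$, with the $L^2$ norm. Let
$P_L$ be the projection onto $\mathcal V$. Sums over $b$ run through an
orthonormal basis of $\mathcal V$, and $\partial_b$ is the derivative with respect
to $A$ in the direction $b$. Note that $\sum_b|b(x)|^2\le CK^3$.

\medskip
{\bf Step 2}: Freeze $A\in\mathcal V$ and put $D=p+A$. Let $\lambda_n,u_n$ be the
eigenvalues and orthonormal eigenfunctions of the Dirichlet operator $\frac12D^2$
on $L^2(\Omega;\C^q)$. The diamagnetic inequality for heat kernels gives
\begin{equation}
\sum_ne^{-t\lambda_n}|u_n(x)|^2\le q(2\pi t)^{-3/2}.
\label{heat}
\end{equation}
We adjoin $2N$ auxiliary levels, for which $\lambda_n=1$ and, by convention,
$u_n=0$. Then $\sum_ne^{-\lambda_n}\le CNK^3$. Let
\[
f_n=f(\lambda_n),\qquad f(\lambda)=\bigl(1+e^{(\lambda-\zeta)/\theta}\bigr)^{-1},
\]
with $\zeta=\zeta(A)$ determined by $\sum_nf_n=N$. The auxiliary levels force
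$\zeta<1$. The operator $\gamma=\sum_nf_n|u_n\rangle\langle u_n|$ has density
$\rho$ and current $j=\sum_nf_n\operatorname{Re}\overline{u_n}Du_n$. Since
$f_n\le e^{1-\lambda_n}$, we have $\rho\le C1_\Omega$, and $\gamma$ is admissible.

Put $w_{mn}=(f_n-f_m)/(\lambda_m-\lambda_n)$, to be read as
$\theta^{-1}f_n(1-f_n)$ when $\lambda_m=\lambda_n$. We claim that
\begin{equation}
\sum_nf_n(1+\lambda_n)^4\le CN,\qquad
\sum_nw_{nn}(1+\lambda_n)^4\le C\sum_nw_{nn}.
\label{mom}
\end{equation}
Only the levels above $2$ need attention. For large $K$,
\[
\sum_{\lambda_n>2}(1+\lambda_n)^4e^{(1-\lambda_n)/\theta}
\le Ce^{-1/(2\theta)}\sum_ne^{-\lambda_n}\le N .
\]
This proves the first bound. It also shows that these levels contribute at most
$N\theta^{-1}e^{(\zeta-1)/\theta}$ to the left side of the second, while the
auxiliary levels contribute at least half that amount to $\sum w_{nn}$.

By the Gibbs variational principle, the lowest energy of $N$ fermions in the field
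$A$ is at least $\sum\lambda_nf_n-\theta\sum s(f_n)$, where
$s(f)=-f\log f-(1-f)\log(1-f)$. The inequality $s(f)\le xf+e^{-x}$ with
$x=\lambda_n+3\log K$ gives $\sum s(f_n)\le CN\log K$. Completing the square in
the definition of $T$ gives
\[
\tfrac12\Tr D^2\gamma=T(\gamma)+\tfrac12I,\qquad I=\int|j|^2/\rho\le CN .
\]
Consequently, on antisymmetric functions and for every $A$,
\begin{equation}
\sum_{i=1}^N\tfrac12(p_i+A(x_i))^2\ge T(\gamma)+\tfrac12I+N-\Tr\gamma-CN\theta\log K .
\label{BO}
\end{equation}

\medskip
{\bf Step 3}: We estimate the response of $\gamma$ to a change of $A$. Let $\Xi$
be either $D$ or multiplication by a bounded real vector field, and let $S$ be a
linear map on $\mathcal V$. We claim that
\begin{equation}
\Bigl|\sum_b\Tr\bigl[(Sb)\cdot\Xi\ \partial_b\gamma\bigr]\Bigr|
\le C\theta^{-1}\|S\|\sqrt N\Bigl(\sum_nf_n\|\Xi u_n\|^2\Bigr)^{1/2}.
\label{resp}
\end{equation}

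Since $\operatorname{div}b=0$, the operator $b\cdot D$ is symmetric and equals
$\partial_b(\frac12D^2)$. The function $f$ is analytic and exponentially decaying
in a strip about the spectrum, and $(D^2+1)^{-2}$ is trace class. The usual
resolvent expansion therefore shows that $\zeta$, and $\rho,j\in L^1$, are $C^1$
functions of $A$, with
\begin{align}
\langle u_m,\partial_b\gamma\,u_n\rangle
&=-w_{mn}\bigl[\langle u_m,b\cdot Du_n\rangle-\langle u_m,u_n\rangle\,\partial_b\zeta\bigr],
\label{der}\\
\partial_b\zeta&=\sum_nw_{nn}\langle u_n,b\cdot Du_n\rangle\Big/\sum_nw_{nn}.
\nonumber
\end{align}

For $\xi\in L^2(\Omega;\C^3\otimes\C^q)$ let
$\sigma_m(\xi)=\sum_b|\langle u_m,b\cdot\xi\rangle|^2$. Bessel's inequality in $b$
gives $\sigma_m(\xi)\le\int|u_m|^2|\xi|^2$, and Bessel's inequality in $m$ gives
$\sum_m\sigma_m(\xi)\le CK^3\|\xi\|^2$. Together with (\ref{heat}) at
$t=1/\lambda$ these yield
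\begin{equation}
\sum_{\lambda_m\le\lambda}\sigma_m(\xi)\le C\min(\lambda^{3/2},K^3)\,\|\xi\|^2 .
\label{count}
\end{equation}
For $\lambda_m\ge\lambda_n$ we have $w_{mn}\le f_n/\theta$. For
$\lambda_m>2(1+\lambda_n)$ we also have $w_{mn}\le2f_n/\lambda_m$. We sum over the
latter range dyadically, using
$\sum_{i\ge0}2^{-i}\min(2^{3i/2},K^3)\le CK\le C/\theta$, and obtain
\begin{equation}
\sum_{m:\,\lambda_m\ge\lambda_n}w_{mn}\sigma_m(\xi)
\le C\theta^{-1}f_n(1+\lambda_n)^{3/2}\|\xi\|^2 .
\label{row}
\end{equation}

Both $(Sb)\cdot\Xi$ and $b\cdot D$ are symmetric, so in each matrix element we may
let them act on the state of {\it lower} energy. By Schwarz's inequality,
(\ref{row}) and $\|Du_n\|^2\le2\lambda_n$, the first term of (\ref{der})
contributes to (\ref{resp}) at most
\begin{multline*}
2\|S\|\sum_n\sum_{m:\,\lambda_m\ge\lambda_n}w_{mn}\,
\sigma_m(\Xi u_n)^{1/2}\sigma_m(Du_n)^{1/2}\\
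\le C\theta^{-1}\|S\|\sum_nf_n(1+\lambda_n)^2\|\Xi u_n\| .
\end{multline*}
For the second term, (\ref{count}) and (\ref{mom}) give
\[
|\nabla_A\zeta|\le\sum_nw_{nn}\sigma_n(Du_n)^{1/2}\Big/\sum_nw_{nn}\le C .
\]
Its contribution is thus at most $C\|S\|\sum_nw_{nn}\sigma_n(\Xi u_n)^{1/2}$,
which obeys the same bound as the first. Schwarz's inequality and (\ref{mom}) now
give (\ref{resp}).

\medskip
{\bf Step 4}: Let $X:\mathcal V\to\mathcal V$ be $C^1$, and let $\Psi$ be
compactly supported in $A$ (such vectors form a core). Expanding
$\|(K^{-3}\nabla_A+X)\Psi\|^2\ge0$ and integrating by parts, we see that the field
energy in (\ref{scaled}) is at least the expectation of the function
\begin{equation}
\frac{\operatorname{div}X-\Tr\nu}{2K^3}-\frac12|X|^2+\frac12|\nu A|^2 .
\label{hardy}
\end{equation}
With the operators $R=P_L\rho P_L$ and $M=(R+\mu^2)^{-1/2}$ on $\mathcal V$, we
choose
\[
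X=M\eta,\qquad\eta=P_Lj+\mu\nu A .
\]

For $v\in\mathcal V$ we have $|\langle v,j\rangle|^2\le I\langle v,Rv\rangle$.
Hence $P_Lj=R^{1/2}y$ with $|y|^2\le I$. Define
$X'=\mu My-R^{1/2}M\nu A$. The operators $R^{1/2}M$ and $\mu M$ commute and their
squares add up to $1$, so
\begin{equation}
|X|^2+|X'|^2=|y|^2+|\nu A|^2,\qquad R^{1/2}MX+\mu MX'=y .
\label{rot}
\end{equation}

To compute the divergence, write $M=\frac2\pi\int_0^\infty S_t\,dt$ with
$S_t=(R+\mu^2+t^2)^{-1}$, and put $v_t=S_t\eta$. Since
$\langle v,j\rangle=\Tr(v\cdot D\,\gamma)$,
\begin{align*}
\operatorname{div}X={}&\Tr M(R+\mu\nu)+\sum_b\Tr\bigl[(Mb)\cdot D\,\partial_b\gamma\bigr]\\
&-\frac2\pi\int_0^\infty\sum_b\Tr\bigl[(S_tb)\cdot v_t\,\partial_b\gamma\bigr]\,dt .
\end{align*}
Here $\|M\|\le1/\mu$ and $\frac2\pi\int\|S_t\|\,dt\le1/\mu$. Moreover, by
(\ref{rot}),
\[
\Bigl(\int\rho|v_t|^2\Bigr)^{1/2}=|R^{1/2}S_t\eta|\le|R^{1/2}M^2\eta|
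=|R^{1/2}MX|\le\sqrt I+|X'| .
\]
By (\ref{resp}) and (\ref{mom}), the last two terms in $\operatorname{div}X$ are
therefore bounded in absolute value by $C\mu^{-1}\theta^{-1}(N+\sqrt N|X'|)$. For
the first term, $0\le1-\mu M\le F_\mu(R)/\mu$ gives
\[
\Tr M(R+\mu\nu)-\Tr\nu=\Tr F_\mu(R)-\Tr(1-\mu M)\nu
\ge(1-\alpha^{-1}K^{-6/5})\Tr F_\mu(R).
\]
Using (\ref{rot}) once more, we find that (\ref{hardy}) is at least
\[
(1-C\theta)\frac{\Tr F_\mu(R)}{2K^3}-\frac I2+\frac12|X'|^2-C\theta\bigl(N+\sqrt N|X'|\bigr).
\]
The last two terms together are at least $-C\theta N$. When we add (\ref{BO}), $I$
cancels. The energy is thus bounded below by the infimum over $A$ of
\[
(1-C\theta)\Bigl\{T(\gamma)+\frac{\Tr F_\mu(R)}{2K^3}+N-\Tr\gamma\Bigr\}
-CN\theta\log K .
\]

Finally, $\Tr F_\mu(R)=\Tr F_\mu(\sqrt\rho P_L\sqrt\rho)$, where $F_\mu$ is
Lipschitz and $\rho\le C1_\Omega$. The kernel of $P_L$ converges to that of $P$
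locally uniformly with all derivatives, so $1_\Omega(P_L-P)1_\Omega\to0$ in trace
norm. As $L\to\infty$ we may thus replace $P_L$ by $P$, uniformly in $A$. The
infimum in the lemma is at most $N$ (take $\gamma=0$), so the factor $1-C\theta$
can be absorbed into the error. \qed

\bigskip
The matching upper bound is the product-state bound of \cite{LL}, with a classical
field added. We write $\|\cdot\|_{\rm tr}$ and $\|\cdot\|_{\rm HS}$ for the trace
and Hilbert--Schmidt norms.

\begin{lemma}\label{upper}
Let $u_1,\dots,u_N\in H^1$ be orthonormal, bounded and compactly supported, let
$\rho=\sum|u_j|^2$, and let $A_0=PA_0\in L^2$ be real. The product of the Slater
determinant of the $u_j$ with a suitable photon state has energy at most
\begin{equation}
\frac12\sum_j\|(p+A_0)u_j\|_2^2+\frac12\|\nu A_0\|_2^2
+\frac{\|\sqrt\rho\,P\|_{\rm tr}}{2K^3}.
\label{up}
\end{equation}
\end{lemma}

To see this, let $S=(P\rho P)^{1/2}$. The operators $S$ and $S\nu^{-1}$ have the
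same singular values as $\sqrt\rho P$ and $\sqrt\rho P\nu^{-1}$. They are trace
class, since this holds for $f(x)g(p)$ whenever $f,g\in L^2$ have compact support
\cite[Theorem 4.5]{Si}. In the vacuum $A$ is Gaussian with covariance
$(2K^3\nu)^{-1}$, so $\langle A,SA\rangle$ is almost surely finite. In the
normalized state proportional to $\exp(-\frac12K^3\langle A,SA\rangle)|0\rangle$
the field has mean zero and covariance $(2K^3)^{-1}(\nu+S)^{-1}$. The field energy
and the expectation of $\frac12\int\rho A^2$ are then both equal to
\[
\tfrac12\bigl\langle|SA|^2\bigr\rangle=(4K^3)^{-1}\Tr S(\nu+S)^{-1}S\le(4K^3)^{-1}\Tr S .
\]
Translating this state by $A_0$ gives (\ref{up}). \qed

\section{ONE-BODY ENERGY}

\subsection{TRACE ASYMPTOTICS}

We need the traces in Lemmas \ref{lower} and \ref{upper} to two orders. Let
$F_0(t)=\sqrt t$ and $L_z(t)=t/(t+z)$ for $z>0$, so that
\begin{equation}
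F_\mu=\frac2\pi\int_0^\infty L_{\mu^2+s^2}\,ds\qquad(\mu\ge0).
\label{rep}
\end{equation}
For any of these functions $F$, and for bounded, compactly supported $\phi\ge0$,
define $\Delta_K$ by
\begin{equation}
\frac{\Tr F(P\phi^2P)}{2K^3}=\beta\int F(\phi^2)+\frac{\Delta_K(F,\phi)}{2K}.
\label{Delta}
\end{equation}
Its expected limit is
\begin{gather*}
W(F,\phi)=\frac1{8\pi^4}\iint\frac{U_F(\phi(x)^2,\phi(y)^2)}{|x-y|^4}\,dx\,dy,\\
U_F(r,s)=\int_0^1\frac{F((1-t)r+ts)-(1-t)F(r)-tF(s)}{t(1-t)}\,dt\ \ge0 .
\end{gather*}
The substitution $w^2=(1-t)u^2+tv^2$ gives
\[
U_{F_0}(u^2,v^2)=2\int_u^v\Bigl(\frac v{w+v}-\frac u{w+u}\Bigr)dw=2J(u,v),
\qquad\text{so}\quad W(F_0,\phi_*)=2c_1 .
\]

We use Widom's formula \cite{W} in the form proved by Sobolev
\cite[Theorem 2.3]{So}, specialized to a ball and with position and momentum
interchanged. Let $\chi=1(|p|<K)$ act on {\it scalar} functions and let
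$0\le\phi\in C_c^\infty(\R^3)$. Suppose that $F\in C^2(\R\setminus\{0\})$
satisfies $|F^{(i)}(t)|\le C|t|^{1/2-i}$ near $0$ for $i=0,1,2$. Then
\begin{equation}
\Tr F(\chi\phi^2\chi)=\beta K^3\int F(\phi^2)+\tfrac12K^2W(F,\phi)+o(K^2).
\label{widom}
\end{equation}
This applies to the even extensions of $F_0$ and $L_z$. We must still account for
the transversality of the field, and allow $\phi$ to depend on $K$.

\begin{lemma}\label{smooth}
Let $0\le\phi\in C_c^\infty(\R^3)$.

{\rm(a)} If $\phi$ is supported in a ball of radius $r\ge1/K$, then
\[
\|\phi P\|_{\rm tr}\le2\beta K^3\int\phi+CK^2r^2\max_{0\le i\le10}r^i\|\nabla^i\phi\|_\infty .
\]

{\rm(b)} As $K\to\infty$, $\Delta_K(L_z,\phi)\to W(L_z,\phi)$ and
$\limsup\Delta_K(F_0,\phi)\le W(F_0,\phi)$.
\end{lemma}

For the proof, let $\pi_n$ project onto momenta in the unit cube $Q_n$ centered at
$n\in\mathbb Z^3$, and write $\langle n\rangle=1+|n|$. Near $Q_n\times Q_{n'}$ the
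kernel $\widehat\phi(k-k')$ and each of its derivatives are
$O(\langle n-n'\rangle^{-10})$. Hence
$\|\pi_n\phi\pi_{n'}\|_{\rm tr}\le C_\phi\langle n-n'\rangle^{-10}$, and for any
matrix symbol $m$,
\begin{equation}
\|\pi_n[\phi,m(p)]\pi_{n'}\|_{\rm tr}
\le C_\phi\langle n-n'\rangle^{-10}\operatorname*{osc}_{Q_n\cup Q_{n'}}m .
\label{block}
\end{equation}
If $\phi$ is supported in the unit ball, then $C_\phi\le C\|\phi\|_{C^{10}}$.

In (a) we may take $r=1\le K$, by scaling. We have
$\|\phi P\|_{\rm tr}\le\Tr P\phi P+\|[\phi,P]\|_{\rm tr}$. The oscillation of the
symbol of $P$ on $Q_n\cup Q_{n'}$ is at most
\[
C\langle n-n'\rangle^2\bigl(\langle n\rangle^{-1}1(|n|\le K)+\langle|n|-K\rangle^{-2}\bigr).
\]
Summing (\ref{block}) over $n,n'$ proves (a).

In (b), constants may depend on $\phi$ and $z$. Let $\varepsilon(k)$ be the real
$3\times2$ matrix with columns $\varepsilon_\sigma(k)$. It satisfies
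$|\nabla^i\varepsilon|\le C|k_\perp|^{-i}$ for $i\le2$, where $k_\perp=(k_1,k_2)$.
The nonzero eigenvalues of $P\phi^2P$ are the squared singular values of
$\phi\,\varepsilon(p)\chi$. Fix $0<\delta<1/2$ and take $K\ge4/\delta$. Call $n$
{\it good} if $|n|\le2K$ and $|n_\perp|\ge\delta K$, and let
$m_l=(\partial_l\varepsilon)(p)\sum_{n\ {\rm good}}\pi_n$. Then
\begin{equation}
\Bigl\|\Bigl([\phi,\varepsilon]-i\sum_{l=1}^3m_l\,(\partial_l\phi)\Bigr)\chi\Bigr\|_{\rm tr}
\le C\delta K^2+C\delta^{-2}K .
\label{comm}
\end{equation}
To check this, consider the blocks $\pi_n(\cdots)\pi_{n'}$. For good $n$, let
$\ell$ be the affine Taylor polynomial of $\varepsilon$ at $n$. Then
$[\phi,\ell(p)]=i\sum_l\partial_l\varepsilon(n)\,\partial_l\phi$ and
$|\varepsilon(k)-\ell(k)|\le C|k-n|^2(\delta K)^{-2}$ for all $k$. Also,
$\nabla\varepsilon$ varies by at most $C(\delta K)^{-2}$ on $Q_n$. By
(\ref{block}), and the block bound for $\partial_l\phi$, the good $n$ contribute at
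most $C\delta^{-2}K$. For the other $n$ with $|n|\le2K$, the oscillation of
$\varepsilon$ is at most $C\langle n-n'\rangle/\langle n_\perp\rangle$, and they
contribute at most $C\delta K^2$. Those with $|n|>2K$ contribute $O(1)$, because
of the factor $\chi$.

Write $\nabla\phi=v\phi+h$ with $v=1(\phi>\delta)\nabla\phi/\phi$. Since
$\phi\ge0$ has bounded second derivatives, $|\nabla\phi|^2\le C\phi$, and so
$\|h\|_1\le C\sqrt\delta$. Therefore
\[
\|m_lh_l\chi\|_{\rm tr}\le\|m_l|h_l|^{1/2}\|_{\rm HS}\,\||h_l|^{1/2}\chi\|_{\rm HS}
\le CK^2\sqrt{\delta\log(1/\delta)} .
\]
Put $Z=i\sum_lm_lv_l$, so that $\|Z\|\le C_\delta/K$. By (\ref{comm}), the
operators $\phi\varepsilon\chi$ and $(\varepsilon+Z)\phi\chi$ differ in trace norm
by at most $CK^2\sqrt{\delta\log(1/\delta)}+C_\delta K$. The same bound holds for
the $\ell^1$ distance of their singular values, and $s\mapsto F(s^2)$ is Lipschitz
for $F=F_0$ and $F=L_z$. Up to an error of this size, then,
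$\Tr F(P\phi^2P)$ equals
\[
\Tr F\bigl(\chi\phi(1+Y+Z^*Z)\phi\chi\bigr),\qquad Y=\varepsilon^*Z+Z^*\varepsilon ,
\]
the trace being taken on $L^2(\R^3;\C^2)$.

Each matrix $\varepsilon^*\partial_l\varepsilon$ is real and antisymmetric, so $Y$
changes sign under conjugation by $\operatorname{diag}(1,-1)$. For large $K$ the
function $g(s)=\Tr F(\chi\phi(1+sY)\phi\chi)$ is therefore even, as well as
concave, on $[-1,1]$. Hence $g(1)\le g(0)=O(K^3)$. For $F=L_z$ we also have
$|g''|\le C\|\chi\phi Y\phi\chi\|_{\rm HS}^2\le C_\delta K$, so that
$g(1)\ge g(0)-C_\delta K$. The term $Z^*Z$ changes the trace by at most
$C_\delta K$, because $0\le Z^*Z\le C_\delta K^{-2}(1+Y)$, $F$ is increasing, and
$F(ct)\le cF(t)$ for $c\ge1$. Finally, $g(0)$ is twice the trace in (\ref{widom}).
Let $K\to\infty$ and then $\delta\to0$. \qed

\begin{lemma}\label{lsc}
We always have $\Delta_K(L_z,\phi)\ge0$, and hence $\Delta_K(F_\mu,\phi)\ge0$. If
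$\phi_K\to\phi_*$ in $H^1$ and $\mu\to0$ along a sequence $K\to\infty$, then
\[
\liminf\Delta_K(F_\mu,\phi_K)\ge2c_1 .
\]
\end{lemma}

To prove this, let $Q=1-P$ and $g=(\phi^2+z)^{-1}$. The Schur complement formula
gives
\begin{align}
z^{-1}K^2\Delta_K(L_z,\phi)&=\Tr\bigl[PgP-P(P\phi^2P+z)^{-1}\bigr]
=\Tr PgQ(QgQ)^{-1}QgP\nonumber\\
&=\sup_{Z=QZP}\bigl\{2\operatorname{Re}\Tr Z^*[g,P]-\Tr Z^*gZ\bigr\}\ \ge0 .
\label{schur}
\end{align}
The supremum is over Hilbert--Schmidt operators, and is attained at
\[
Z=(QgQ)^{-1}QgP=-[\phi^2,P]P(P\phi^2P+z)^{-1}.
\]

In terms of spherical Bessel functions, the convolution kernel of $P$ is
\[
P(x)=\frac1{2\pi^2}\int_0^K\Bigl[(1-\hat x\otimes\hat x)j_0(k|x|)
-(1-3\hat x\otimes\hat x)\frac{j_1(k|x|)}{k|x|}\Bigr]k^2dk .
\]
From $(s^2j_1)'=s^2j_0$ and $|j_1(s)|\le C/s$ we get $|P(x)|\le CK|x|^{-2}$. In
particular $\|[u,P]\|_{\rm HS}\le CK\|u\|_{H^1}$.

Now let $\phi$ be a mollification of $\phi_*$, and let $Z$ be its optimizer. Since
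$ZZ^*\le z^{-2}[\phi^2,P][\phi^2,P]^*$, we have $\|Z\|_{\rm HS}\le C_zK$, and the
density of $ZZ^*$ at $x$ is at most
\[
C_zK^2\int\frac{|\phi(x)^2-\phi(y)^2|^2}{|x-y|^4}\,dy\le C_zK^2 .
\]
These bounds are uniform in the mollification. Using this $Z$ as a trial operator
in (\ref{schur}) for $g_K=(\phi_K^2+z)^{-1}$ gives
\[
\Delta_K(L_z,\phi_K)\ge\Delta_K(L_z,\phi)-C_z\bigl(\|g_K-g\|_{H^1}+\|g_K-g\|_1\bigr).
\]
Let $K\to\infty$ and then $\phi\to\phi_*$. The two norms tend to zero, so Lemma
\ref{smooth}(b) and Fatou's lemma give
$\liminf\Delta_K(L_z,\phi_K)\ge W(L_z,\phi_*)$. By (\ref{rep}) and a change of
variables,
\[
\Delta_K(F_\mu,\phi_K)\ge\frac2\pi\int_\mu^\infty\Delta_K(L_{s^2},\phi_K)\,ds .
\]
By Fatou's lemma again, the lower limit of the right side is at least
$\frac2\pi\int_0^\infty W(L_{s^2},\phi_*)\,ds=W(F_0,\phi_*)=2c_1$. \qed

\subsection{LOWER AND UPPER BOUNDS}

{\it Theorem \ref{one}:} We begin with the lower bound. For $\phi\ge0$ with
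$\|\phi\|_2\le1$ put
\[
\mathcal G_\mu(\phi)=\frac12\int|\nabla\phi|^2+\beta\int F_\mu(\phi^2)+1-\int\phi^2 .
\]
The diamagnetic and Hoffmann-Ostenhof inequalities (see \cite{LS}) give
$T(\gamma)\ge\frac12\|\nabla\sqrt{\rho_\gamma}\|_2^2$. Lemma \ref{lower} and
(\ref{Delta}) thus provide bounded, compactly supported functions $\phi_K$ with
\begin{equation}
E(1)\ge\mathcal G_\mu(\phi_K)+\frac{\Delta_K(F_\mu,\phi_K)}{2K}-o(1/K),\qquad\mu=K^{-4/5}.
\label{almost}
\end{equation}
Since $\mu\gg1/K$, we must show that the regularization costs much less than $\mu$.

\begin{lemma}\label{reg}
For small $\mu$, $\mathcal G_\mu\ge c_0-C\mu^{4/3}$. If $\mu_n\to0$ and
$\mathcal G_{\mu_n}(\phi_n)\to c_0$, then a subsequence of translates of the
$\phi_n$ converges to $\phi_*$ in $H^1$.
\end{lemma}

For the proof, write $\Phi(u)=F_\mu(u^2)$. From $\Phi(u)\ge u^2/(u+\mu)\ge u-\mu$
we get, for $t\ge\mu$,
\begin{equation}
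(u-t)_+\le\Phi(u)-(t-\mu)1(u>t),\qquad u^2-(u-t)_+^2\le4t\,\Phi(u).
\label{elem}
\end{equation}
If $\mathcal G_\mu(\phi)\le1$, then $\phi^t=(\phi-t)_+$ therefore satisfies
$\|\phi-\phi^t\|_2^2\le Ct$ and
\begin{equation}
\mathcal G_0(\phi^t)+\tfrac12\|\nabla(\phi-\phi^t)\|_2^2+\beta(t-\mu)\,|\{\phi>t\}|
\le\mathcal G_\mu(\phi)+Ct .
\label{trunc}
\end{equation}
On the other hand, (\ref{nash}) gives, for $m=\|\psi\|_2^2\le1$,
\begin{equation}
\mathcal G_0(\psi)\ge c_0m^{5/7}+1-m\ge c_0+(1-c_0)(1-m).
\label{G0}
\end{equation}

For the first assertion we may assume that $\mathcal G_\mu(\phi)\le c_0$ and, by
rearrangement, that $\phi$ is radial and decreasing. Take $t=\mu^{2/3}$. By
(\ref{trunc}), (\ref{G0}) and $\mathcal G_0(0)=1$, the set $\{\phi>t\}$ is a ball
whose radius satisfies $0<r\le C$. Inside it
$\phi-\Phi(\phi)\le\mu^2/\phi\le t^2$. Outside it we use
$\phi^2\le4t\Phi(\phi)$ and the arithmetic-geometric mean inequality, as in the
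Modica--Mortola argument:
\begin{align*}
\int_{|x|>r}\bigl(\tfrac12|\nabla\phi|^2+\beta\Phi(\phi)-\phi^2\bigr)
&\ge4\pi r^2\int_\mu^t\sqrt{2(\beta-4t)(u-\mu)}\,du\\
&\ge\tfrac{8\pi}3r^2\sqrt{2\beta}\,t^{3/2}-Ct^2 .
\end{align*}
Let $\psi=\phi$ for $|x|\le r$ and $\psi=\frac\beta2(r_1-|x|)_+^2$ for $|x|>r$,
where $r_1=r+\sqrt{2t/\beta}$. Then $\psi\in H^1$. The region $|x|>r$ contributes
at most $\frac{8\pi}3r_1^2\sqrt{2\beta}\,t^{3/2}$ to $\mathcal E(\psi)$, and
$r_1^2-r^2\le C\sqrt t$. With $m=\int_{|x|\le r}\phi^2\le\|\psi\|_2^2$ we conclude
that
\[
\mathcal G_\mu(\phi)+Ct^2\ge\mathcal E(\psi)+1-m\ge c_0m^{5/7}+1-m\ge c_0 .
\]

For the second assertion let $\psi_n=(\phi_n-\mu_n)_+$. By (\ref{trunc}) and
(\ref{G0}), $\phi_n-\psi_n\to0$ in $H^1$, $\|\psi_n\|_2\to1$ and
$\mathcal E(\psi_n)\to c_0$. The $\psi_n$ are bounded in $H^1\cap L^1$ and do not
tend to zero in $L^2$. By Lieb's translation lemma \cite{L}, a subsequence of
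translates has a weak and almost everywhere limit $\psi\ne0$. With
$m=\|\psi\|_2^2$, the Brezis--Lieb lemma \cite{BL} and (\ref{nash}) give
\[
c_0=\mathcal E(\psi)+\lim\mathcal E(\psi_n-\psi)\ge c_0\bigl(m^{5/7}+(1-m)^{5/7}\bigr).
\]
Hence $m=1$, $\psi$ is a translate of $\phi_*$, and
$\mathcal E(\psi_n-\psi)\to0$. \qed

\bigskip
We return to (\ref{almost}). It suffices to consider sequences $K\to\infty$ along
which $K(E(1)-c_0)$ is bounded above. Since $\Delta_K\ge0$, we then have
$\mathcal G_\mu(\phi_K)\to c_0$. After translating and passing to a subsequence,
$\phi_K\to\phi_*$ in $H^1$. As $\mu^{4/3}=K^{-16/15}$, Lemmas \ref{reg} and
\ref{lsc} give $\liminf K(E(1)-c_0)\ge c_1$.

For the upper bound use Lemma \ref{upper} with $u_1=\phi_*$ and $A_0=0$:
\[
E(1)\le c_0+\frac{\Delta_K(F_0,\phi_*)}{2K}.
\]
The function $\phi_*$ is smooth up to the boundary of its support, where it
vanishes like the square of $d(x)=(z_0/\kappa-|x|)_+$. Let
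$\eta_r=\eta(d/r)$, with $\eta$ smooth and increasing, $\eta=0$ on $[0,1]$ and
$\eta=1$ on $[2,\infty)$. For small $\delta$ write
\[
\phi_*=\eta_\delta^2\phi_*+\sum_r(\eta_r^2-\eta_{2r}^2)\phi_*+\phi_{\rm rest},
\]
where $r$ runs through those of $\delta/2,\delta/4,\dots$ that are at least $1/K$.
Each term of the sum splits into $O(r^{-2})$ smooth functions $u\ge0$, each
supported in a ball of radius $r$ and satisfying $r^i|\nabla^iu|\le Cr^2$ for
$i\le10$. Also $0\le\phi_{\rm rest}\le CK^{-2}$ on a fixed ball, so
$\|\phi_{\rm rest}P\|_{\rm tr}\le CK$. The triangle inequality for
$\Tr F_0(P\phi^2P)=\|\phi P\|_{\rm tr}$ and Lemma \ref{smooth}(a) give
\[
\Delta_K(F_0,\phi_*)\le\Delta_K(F_0,\eta_\delta^2\phi_*)+C\delta^2+C/K .
\]
Apply Lemma \ref{smooth}(b) and let $\delta\to0$. The functions
$\eta_\delta\sqrt{\phi_*}$ are uniformly Lipschitz, so
$W(F_0,\eta_\delta^2\phi_*)\to2c_1$ by dominated convergence. Thus
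$\limsup K(E(1)-c_0)\le c_1$. \qed

\section{MANY-BODY ENERGIES}

\subsection{BOSONS}

{\it Theorem \ref{bos}:} In the original units, $H(N)$ is the average over $j$ of
the operators
\[
H_j=\frac N2\bigl(p_j+\sqrt\alpha A(x_j)\bigr)^2+H_f .
\]
A dilation turns $H_j$ into $N^{-1}$ times the one-particle Hamiltonian with
cutoff $N\Lambda$, and it preserves product states. Hence
$E_0^{boson}(N)\ge N^{-1}E_0|_{\Lambda\to N\Lambda}$. Conversely, the expectation
of $H(N)$ in $\phi^{\otimes N}\otimes\Psi$ equals that of $H_1$ in
$\phi\otimes\Psi$. The upper bound in Theorem \ref{one} came from such a product
state, so the two bounds agree to both orders. \qed

\medskip
The same reduction, combined with \cite{F}, would already give the first of the
two terms. For fermions it gives nothing extensive.

\subsection{FERMIONS}

{\it Theorem \ref{fer}:} Placing trial states far apart shows that $e_q(N)$ is
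subadditive, so $e_q=\lim e_q(N)/N=\inf e_q(N)/N$. By the diamagnetic inequality,
$e_q(1)=c_0<1$. We set $e_q(0)=0$.

\medskip
{\bf Step 1}: For the lower bound, we first note that every admissible $\gamma$
satisfies
\begin{equation}
T(\gamma)+\beta\int\sqrt{\rho_\gamma}+N-\Tr\gamma\ge e_q(N).
\label{relax}
\end{equation}
It is enough to prove this with $T(\gamma)$ replaced by
$\frac12\Tr(p+A_0)^2\gamma$ for fixed $A_0$ and, by monotone convergence, for
$\gamma$ of finite rank. The left side is concave in $\gamma$, and $\gamma$ is a
convex combination of projections onto sets of $n\le N$ of its eigenfunctions. For
such a projection, after approximating the eigenfunctions by smooth ones, the left
side is at least $e_q(n)+N-n\ge e_q(N)$.

Given an admissible $\gamma$, let $\phi=\sqrt{\rho_\gamma}$ and
$\eta=(1-\mu/\phi)_+$. Let $\tau\ge|\nabla\phi|^2$ be the density of
$\sum_l(p+A_0)_l\,\gamma\,(p+A_0)_l$. The corresponding density for
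$\eta\gamma\eta$ is
\[
\eta^2\bigl(\tau-|\nabla\phi|^2\bigr)+|\nabla(\phi-\mu)_+|^2\le\tau .
\]
Thus $\eta\gamma\eta$ is admissible, its density is $(\phi-\mu)_+^2$, and
$T(\eta\gamma\eta)\le T(\gamma)$. Apply (\ref{relax}) to it and use (\ref{elem})
with $t=\mu$:
\[
T(\gamma)+(\beta+4\mu)\int F_\mu(\rho_\gamma)+N-\Tr\gamma\ge e_q(N).
\]
Since $\Delta_K(F_\mu,\phi)\ge0$, the infimum in Lemma \ref{lower} is at least
$e_q(N)/(1+4\mu/\beta)$. As $e_q(N)\le N$, we get, for all $N$,
\begin{equation}
E(N)\ge e_q(N)-CNK^{-4/5}.
\end{equation}

\medskip
{\bf Step 2}: For the upper bound, let $\overline E(N)\ge E(N)$ be the infimum of
(\ref{up}). It is subadditive in $N$. Indeed, when two trial configurations are
moved apart the cross terms involving $A_0$ vanish, because fields in the range of
$P$ are square integrable and tend to zero at infinity, and the last term obeys the
triangle inequality.

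We claim that $\limsup_{K\to\infty}\overline E(N)\le e_q(N)$ for each $N$. Take
$u_j,A_0$ as in (\ref{eq}). A smooth gauge transformation replaces $A_0$ by its
divergence-free part, which lies in every Sobolev space $H^s$. Then $PA_0\to A_0$
uniformly, and $\|\nu PA_0\|_2\to0$. For any $u\in C_c^\infty$ with
$u\ge\sqrt\rho$, Lemma \ref{smooth}(a) gives
\[
\|\sqrt\rho P\|_{\rm tr}\le\|uP\|_{\rm tr}\le2\beta K^3\int u+O(K^2).
\]
Since $\int u$ can be made arbitrarily close to $\int\sqrt\rho$, the claim follows.

Given $\delta>0$, choose $n$ with $e_q(n)\le n(e_q+\delta)$. For large $K$ we have
$\overline E(n)\le n(e_q+2\delta)$ and $\overline E(1)\le1$. For all
$N\ge n/\delta$, subadditivity then gives
\[
\overline E(N)\le N(e_q+2\delta)+n\le e_q(N)+3\delta N .
\]
The finitely many remaining $N$ are covered by the claim. This proves
(\ref{ferlim}).

\medskip
{\bf Step 3}: It remains to prove (\ref{eqb}). The magnetic Lieb--Thirring
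inequality \cite{LS} states that
$\sum\|(p+A_0)u_j\|_2^2\ge cq^{-2/3}\int\rho^{5/3}$ for orthonormal $u_j$ and any
$A_0$. Since $q^{-2/3}\rho^{5/3}+\rho^{1/2}\ge q^{-2/7}\rho$, the lower bound
follows.

For the upper bound take $A_0=0$ and fill the Dirichlet levels of a cube of volume
$V$ up to momentum $k_F$. As $V\to\infty$, $N/V\to q\beta k_F^3$ and the kinetic
energy per particle tends to $\frac3{10}k_F^2$. Also $\int\sqrt\rho\le\sqrt{NV}$.
Hence
\[
e_q\le\tfrac3{10}k_F^2+(\beta/q)^{1/2}k_F^{-3/2}.
\]
For $k_F^7=25\beta/(4q)$ the right side is $\frac7{10}k_F^2=(k_F/\kappa)^2c_0$,
which is the bound in (\ref{eqb}). \qed

\bigskip
{\it Corollary \ref{bind}:} By (\ref{eqb}), $e_q(N)\le0.89\,Nc_0$ for all large
$N$. If $q\ge2$, two particles can share one spatial wave function, so
$e_q(2)\le2^{5/7}c_0$. Subadditivity then gives
$e_q(N)\le\frac13(1+2^{5/7})Nc_0\le0.89\,Nc_0$ for every $N\ge2$. Now use
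(\ref{ferlim}). \qed

\bigskip
Finally, suppose the repulsion $\alpha\sum_{i<j}|x_i-x_j|^{-1}$ is added to
(\ref{ham}). It is positive, so Step 1 is unaffected. In the units of
(\ref{scaled}) its coefficient is $K^{-6}$. If its expectation is included in
$\overline E(N)$, both the subadditivity and the limit at fixed $N$ in Step 2
survive. Theorem \ref{fer} and Corollary \ref{bind} therefore hold unchanged.

\end{document}
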